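\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\step}[1]{\medskip\noindent{\it #1}}

\title{An $h$-principle for Sobolev solutions of the eikonal equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the plane, a unit-length gradient field of class $W^{1,1}$ is locally Lipschitz away from isolated vortices. We prove that in every dimension $N\geq3$ this regularizing effect gives way to an $h$-principle: there is $p_N>1$ such that, for $p<p_N$, every $1$-Lipschitz function is a locally uniform limit of exact $W^{2,p}_{loc}$ solutions of $|\nabla\psi|=1$. One can take $p_3=3-d_A\approx1.694$, where $d_A$ is the dimension of the Apollonian gasket, and $p_N\geq cN$. Conversely, for $p\geq\lceil N/2\rceil$ the solutions of class $W^{2,p}$ obey a universal interior estimate, so the critical exponent has order $N$. As an application, we find the optimal scaling of the Aviles-Giga energy near a strict subsolution in high dimension.
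\end{abstract}

\section{Introduction}

This article is about the vector fields $u=\nabla\psi$ generated by solutions of the eikonal equation
\begin{equation}\label{eik}
|\nabla\psi|=1\quad\text{a.e. in }\Omega\subset\R^N.
\end{equation}
The two ends of the regularity scale are well understood. A pointwise differentiable solution is locally $C^{1,1}$, its gradient is constant along straight lines that cannot cross, and it is affine if $\Omega=\R^N$ (see Caffarelli-Crandall \cite{CC} and Ignat \cite{Ig24}). Lipschitz solutions, on the other hand, satisfy an $h$-principle: by folding the graph often enough, one approximates any $1$-Lipschitz function (see e.g. \cite{DM}).

A fold is a hypersurface across which $u$ jumps. The assumption $u\in W^{1,p}$ excludes folds. It leaves room for the vortex $u^\star(x)=x/|x|$ if $p<N$, and for the vortex line $\nabla|(x_1,\dots,x_{N-1})|$ if $p<N-1$. Our purpose is to decide whether these fold-free solutions are rigid or flexible.

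\subsection{The regularizing effect in dimension $N=2$}

In the plane they are rigid. Ignat \cite{Ig12} proved that $W^{1,1}$ fields satisfy the kinetic formulation
$$
\xi^\perp\cdot\nabla \mathbf 1_{\{u\cdot\xi>0\}}=0\quad\text{for all }\xi\in\Ss^1,
$$
whose solutions had been classified by Jabin-Otto-Perthame \cite{JOP}.

\begin{thm}[\cite{JOP,Ig12}]\label{thm:2d}
Let $\Omega\subset\R^2$ be open and let $\psi\in W^{2,1}_{loc}(\Omega)$ solve \eqref{eik}. Then $\nabla\psi$ is locally Lipschitz outside a locally finite set, and $\nabla\psi=\pm u^\star(\cdot-P)$ near each point $P$ of this set.
\end{thm}

Fractional versions are due to Ignat \cite{Ig12}, De Lellis-Ignat \cite{DI} and Lamy-Lorent-Peng \cite{LLP}.

\begin{rem}
The motivation for \cite{JOP} comes from the Aviles-Giga energy
\begin{equation}\label{AG}
E_\eps(\psi)=\int_\Omega \eps|\nabla^2\psi|^2+\frac1\eps\big(1-|\nabla\psi|^2\big)^2\,dx .
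\end{equation}
For $N=2$, a bound on $E_\eps$ makes the gradients precompact \cite{ADM,DKMO}, and limits of vanishing energy have the structure of Theorem \ref{thm:2d}.
\end{rem}

\subsection{The problem in dimension $N\geq3$}

Bochard-Ignat \cite{BI} extended the kinetic formulation to $N\geq3$ and proved that it selects constants and vortices. They also observed that it fails for general smooth solutions and for the vortex line. It therefore does not describe Sobolev solutions, and one has to ask what becomes of Theorem \ref{thm:2d}. The energy \eqref{AG} is also less understood. De Lellis \cite{DL} showed that one-dimensional transition layers are not optimal for $N\geq3$, and Novack-Yan \cite{NY} list compactness and the form of the limit energy as open questions.

A new phenomenon appears in $\R^3$. The distance to a circle is singular only on the circle and on its axis, and it has characteristics that start on the first curve and end on the second. This is the simplest \emph{focal conic domain} of smectic liquid crystals. Physicists have long known how to assemble such domains. They fit along cones \cite{Fr,KL}, they match spherical layers \cite{SK}, they can be arranged in Apollonian packings \cite{Bid,KL}, and they are related to each other by Lorentz transformations \cite{ACMK,Lia}. We use all of these ideas in Section \ref{sec:fcd}.

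\section{Main results}

Let $d_A$ be the Hausdorff dimension of the Apollonian gasket. One has $1.300<d_A<1.315$ by \cite{Bo1,Bo2}, and numerically $d_A\approx1.3057$ \cite{McM}. Our main result is the following.

\begin{thm}[Flexibility]\label{thm:flex}
For every $N\geq3$ there is $p_N>1$ with the following property. If $1\leq p<p_N$, $\delta>0$ and $g_0:\R^N\to\R$ satisfies $\Lip(g_0)<1$, then there exists $\psi\in W^{2,p}_{loc}(\R^N)$ such that
$$
|\nabla\psi|=1\ \text{ a.e. in }\R^N\qquad\text{and}\qquad \|\psi-g_0\|_{L^\infty(\R^N)}\leq\delta .
$$
Moreover, one can take
\begin{enumerate}
\item[(i)] $p_3=3-d_A$;
\item[(ii)] $p_N\geq cN$ for all $N\geq3$, where $c>0$ is an absolute constant.
\end{enumerate}
\end{thm}

In particular, the locally uniform closure of the $W^{2,p}_{loc}$ solutions is the set of all $1$-Lipschitz functions. There are bounded entire solutions without any fold, and in high dimension they have a locally square integrable Hessian. It also follows that, for $N\geq3$, no kinetic formulation that holds for all $W^{1,1}$ fields can imply strong compactness.

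The second result shows that the growth in (ii) has the right order. It is the counterpart of Theorem \ref{thm:2d} in any dimension.

\begin{thm}[Rigidity]\label{thm:rigid}
Let $N\geq2$, let $k\geq N/2$ be an integer and let $\Omega\subset\R^N$ be open and convex. If $\psi\in W^{2,k}_{loc}(\Omega)$ solves \eqref{eik}, then:
\begin{enumerate}
\item[(a)] for every $x\in\Omega$ there are $\xi\in\Ss^{N-1}$ and a sign such that $\psi(x+t\xi)=\psi(x)\pm t$ for all $t\geq0$ with $x+t\xi\in\Omega$;
\item[(b)] if $B_{4R}\subset\Omega$ and $B_R$ is the concentric ball, then for all $\lambda>0$
$$
\big|\{x\in B_R:\ R|\nabla^2\psi(x)|>\lambda\}\big|\leq C(N,k)\,R^N\lambda^{-k-1};
$$
\item[(c)] if $\Omega=\R^N$, then $\psi$ is convex or concave.
\end{enumerate}
\end{thm}

For $N\geq4$ the theorem covers vortex lines. The exponent in (b) is optimal for $k<N$, as $\psi=|(x_1,\dots,x_{k+1})|$ shows. The assumption is optimal for (a) and (c). Indeed, for $N\geq3$ the distance to a round sphere of dimension $\lceil N/2\rceil-1$ violates both, and it belongs to $W^{2,p}_{loc}$ for all $p<\lceil N/2\rceil$.

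By (b), the solutions of class $W^{2,k}_{loc}$ form a closed set under locally uniform convergence. If $p_c(N)$ denotes the supremum of the exponents for which the conclusion of Theorem \ref{thm:flex} holds, we obtain
$$
1.68<3-d_A\leq p_c(3)\leq2,\qquad cN\leq p_c(N)\leq\lceil N/2\rceil .
$$
We do not determine the exact value of $p_c(N)$, and we make no attempt to optimize $c$.

The two theorems have the following consequence for the energy \eqref{AG}.

\begin{cor}\label{cor:AG}
Let $N\geq3$, let $\Omega$ be a ball of radius $R$, and let $\Lip(g_0)\leq\theta<1$ and $0<\delta<(1-\theta)R/2$. Set
$$
e_\eps=\inf\{E_\eps(\psi):\ \psi\in H^2(\Omega),\ |\psi-g_0|\leq\delta\text{ in }\Omega\}.
$$
Then, as $\eps\to0$:
\begin{enumerate}
\item[(i)] $e_\eps=O(\eps^{p-1})$ whenever $1<p\leq2$ and $p<p_N$; for $N=3$ this gives $e_\eps=O(\eps^{0.68})$;
\item[(ii)] if $N$ is large enough, $e_\eps/\eps$ has a finite positive limit;
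\item[(iii)] if $N\leq4$, then $e_\eps/\eps\to\infty$.
\end{enumerate}
\end{cor}

So in high dimension the oscillations needed to follow a strict subsolution cost no more, in order of magnitude, than a smooth bending of the level sets.

We now describe the proof of Theorem \ref{thm:flex}. The Hessian of a solution is controlled by the distance to the nearer end of the characteristic. We therefore need characteristics that focus at \emph{both} ends, with high multiplicity. For (i) we approximate $g_0$ by a maximum of cones. The folds of this function look like spherical polygons when seen from the vertices. We pack them with caps and insert a focal conic domain over each cap, which removes every fold and creates no error.

This first construction has singularities of codimension two and cannot reach $p=2$. For (ii) we remove a family of holes from a graph close to that of $g_0$, and we take the largest $1$-Lipschitz extension of what remains. A Lagrange multiplier argument shows that the characteristics focus with multiplicity at least $N-\kappa$ if the centers of the holes that meet at any one point span at most $\kappa$ dimensions. We then build a random arrangement with $\kappa\leq4N/5$ whose complement has codimension of order $N$. It relies on concentration of measure in the cube.

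\medskip

Section \ref{sec:char} collects the facts we need on characteristics. Section \ref{sec:fcd} proves Theorem \ref{thm:flex} with some $p_N>1$, and with the value (i). Sections \ref{sec:holes} and \ref{sec:random} prove (ii). Theorem \ref{thm:rigid} and Corollary \ref{cor:AG} are proved in Section \ref{sec:rigid}.

\section{Characteristics of Lipschitz functions}\label{sec:char}

Let $\psi:\R^N\to\R$ be $1$-Lipschitz. An oriented segment $[y,z]$ is \emph{calibrated} if $\psi(z)-\psi(y)=|z-y|$. Let $\ell(x)\in[0,\infty]$ be the supremum of the $\tau\geq0$ such that $x$ is the midpoint of a calibrated segment of length $2\tau$.

If $|\xi|=1$ and $[x-\tau\xi,x]$ is calibrated, then for all $h\in\R^N$
\begin{equation}\label{up}
\psi(x+h)\leq\psi(x)-\tau+|h+\tau\xi|\leq\psi(x)+\xi\cdot h+\frac{|h|^2}{2\tau}.
\end{equation}
Likewise, if $[x,x+\tau\xi]$ is calibrated, then
\begin{equation}\label{down}
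\psi(x+h)\geq\psi(x)+\xi\cdot h-\frac{|h|^2}{2\tau}.
\end{equation}
The next lemma is standard in optimal transport (compare \cite{EG,CFM}).

\begin{lem}\label{lem:ray}
\begin{enumerate}
\item[(a)] If $\ell(x)>0$, then $\psi$ is differentiable at $x$, and every calibrated segment containing $x$ has direction $\nabla\psi(x)$. If $\ell(x),\ell(x')\geq\tau>0$, then $|\nabla\psi(x)-\nabla\psi(x')|\leq3|x-x'|/\tau$.
\item[(b)] If $p>1$ and $1/\ell\in L^p_{loc}$, then $\psi\in W^{2,p}_{loc}$ and $|\nabla\psi|=1$ a.e.
\item[(c)] If $1$-Lipschitz functions $\psi_n$ converge locally uniformly to $\psi$, then $\limsup\ell_n(x)\leq\ell(x)$ for every $x$.
\end{enumerate}
\end{lem}

\begin{proof}
Differentiability follows from \eqref{up} and \eqref{down}, and it determines the direction of the segments. Let $d=|x-x'|$ and $|h|=d$. Expanding $\psi(x'+h)-\psi(x')$ once around $x'$ and once around $x$ gives
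$$
|(\nabla\psi(x)-\nabla\psi(x'))\cdot h|\leq\frac{d^2+4d^2+d^2}{2\tau},
$$
which proves (a). Hence $|\nabla\psi(x+h)-\nabla\psi(x)|\leq3|h|\big(1/\ell(x)+1/\ell(x+h)\big)$, and (b) follows from the difference quotient criterion. For (c), note that limits of calibrated segments are calibrated.
\end{proof}

Following \cite{ACMK}, we view graphs in Minkowski space $\R^N\times\R$, with the quadratic form
$$
Q(x,t)=|x|^2-t^2 .
$$
Capital letters denote points of this space and the corresponding small letters their projections on $\R^N$. Calibrated segments are the projections of the null segments contained in the graph.

A \emph{frame} is a system of coordinates obtained by a translation and a Lorentz transformation preserving the time orientation. The graph of a $1$-Lipschitz function meets every timelike line exactly once, so it is such a graph in every frame. The resulting map between the two copies of $\R^N$ is bi-Lipschitz, with a constant controlled by the norm of the Lorentz transformation.

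\section{Focal conic domains}\label{sec:fcd}

\subsection{Packings}

A \emph{packing} of an open set is a family of disjoint open balls contained in it and covering it up to a null set. On a sphere the balls are caps of angular radius less than $\pi$. We use the theorem of Boyd \cite{Bo2}: the Apollonian packing of the curvilinear triangle between three mutually tangent discs satisfies $\sum r^\alpha<\infty$ for every $\alpha>d_A$, where $r$ runs over the radii.

\begin{lem}\label{lem:pack}
For every $n\geq2$ there is $\alpha_n<n$ such that, for all $\alpha>\alpha_n$, any intersection $F\subset\Ss^n$ of finitely many open caps has a packing with $\sum r^\alpha<\infty$. One can take $\alpha_2=d_A$.
\end{lem}

\begin{proof}
We project stereographically from a point outside $\overline F$. This preserves balls and changes radii by a bounded factor. It remains to pack a bounded open set $U\subset\R^n$ whose complement is a finite union of closed balls, half-spaces and exteriors of balls.

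\step{General $n$.} For $k=0,1,\dots$ choose a maximal family of open balls of radius $2^{-k}$ in $U$ that are disjoint from each other and from the earlier ones. Let $K$ be $\overline U$ minus all the balls. If $x\in K$ and $r=2^{-k}$, then $B_r(x)$ meets either $\R^n\setminus U$ or a chosen ball of radius at least $r$. For small $r$, the ball $B_{3r}(x)$ thus contains a ball of radius $r$ that misses $K$.

Consequently there is an integer $M=M(n)$ such that every small cube, cut into $M^n$ equal cubes, has one of them disjoint from $K$. With $\alpha_n=\log(M^n-1)/\log M<n$, iteration gives $|\{\dist(\cdot,K)\leq r\}|\leq Cr^{n-\alpha_n}$ for $r\leq1$. So $|K|=0$. Since the boundary of every chosen ball lies in $K$, there are at most $Cr^{-\alpha_n}$ balls of radius $r$.

\step{The case $n=2$.} Fix $\alpha>d_A$ and a large $M$. The \emph{tiles} of generation $k$ are the open discs and the open curvilinear triangles of the hexagonal arrangement of tangent discs of radius $M^{-k}$. Start from $U_0=U$. At step $k$, select the tiles of generation $k$ contained in $U_k$, and remove their closures to obtain $U_{k+1}$.

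Let $b_k$ be the number of \emph{bad} tiles of generation $k$, namely those whose closure meets $\partial U_k$. Their closures cover $U_{k+1}$, and $\partial U_{k+1}$ lies in the union of $\partial U_k$ and their boundaries. Hence
$$
b_k\leq C\Big(M^k+\sum_{j<k}b_jM^{k-j}\Big),\qquad\text{so that}\qquad b_k\leq(1+C)^{k+1}M^k,
$$
with $C$ independent of $M$. At most $CM^2b_k$ tiles are selected at step $k+1$.

We keep the selected discs and fill the selected triangles with their Apollonian packings. A tile of generation $k$ contributes at most $C_\alpha M^{-k\alpha}$ to $\sum r^\alpha$. If $M^{\alpha-1}>1+C$ and $M>1+C$, the sum converges and $|U_{k+1}|\leq Cb_kM^{-2k}\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:flex} for exponents below $2$}

Let $N\geq3$ and $\theta=\Lip(g_0)<1$. We fix $1<p<2$ with $N-p>\alpha_{N-1}$. Such exponents exist, and for $N=3$ the condition reads $p<3-d_A$. The constants $c,C$ below depend only on $N,\theta,p$. By scaling, it suffices to find a solution with $|\psi-g_0|\leq C$.

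\step{Step 1: A maximum of cones.} For $Z=(z,h)$ put $c_Z(x)=h-|x-z|$. Let $\psi_0=\max c_Z$, where $Z$ runs over the \emph{sites} $(z,g_0(z))$, $z\in\Z^N$. Then $g_0-\sqrt N\leq\psi_0\leq g_0$, and the cell $V_Z=\{\psi_0=c_Z\}$ lies in $B_C(z)$.

Let $Z'=Z+(e,a)$ be another site, so that $|a|\leq\theta|e|$. For $x=z+r\omega$ with $r>0$ and $|\omega|=1$, the inequality $c_Z(x)\geq c_{Z'}(x)$ is equivalent to
$$
\frac1r\geq\lambda_{Z'}(\omega):=\frac{2(\omega\cdot e+a)}{|e|^2-a^2}.
$$
These functions of $\omega$ are affine and pairwise distinct. Their maximum is at least $c$, and only finitely many of them reach it. Let $F_{ZZ'}$ be the interior in $\Ss^{N-1}$ of the set where $\lambda_{Z'}$ is maximal. If it is not empty, it is a finite intersection of open caps, and $|e|\leq C$. For fixed $Z$ these faces are disjoint and cover the sphere up to a null set.

The map $\omega\mapsto z+\omega/\lambda_{Z'}(\omega)$ sends $F_{ZZ'}$ onto the \emph{wall} between $V_Z$ and $V_{Z'}$, which is the relative interior of $V_Z\cap V_{Z'}$ in the hypersurface $\{c_Z=c_{Z'}\}$. For each wall we choose one of its two sites as $Z$, and we pack $F_{ZZ'}$ by caps $D$ with
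\begin{equation}\label{sum}
\sum r_D^{N-p}<\infty .
\end{equation}
Let $C_D$ be the double cone formed by the segments $[y,z)$ and $[y,z')$, where $y$ runs over the image of $D$ in the wall. The double cones cover $\R^N$ up to a null set. We see in Step 3 that they are open; as they overlap only in null sets, they are disjoint. On $C_D$ we have $\psi_0=f:=\max(c_Z,c_{Z'})$.

\step{Step 2: A frame adapted to one cap.} Write $\partial D=\{\omega\cdot\nu=\cos r_D\}$ and consider
$$
\Gamma=\big\{Z+(\omega,-1)/\lambda_{Z'}(\omega):\ \omega\in\partial D\big\}.
$$
This is the intersection of the cone $\{Q(\cdot-Z)=0\}$ with the $(N-1)$-plane
$$
P=\big\{X=(x,t):\ Q(X-Z)=Q(X-Z'),\ \ (x-z)\cdot\nu=(h-t)\cos r_D\big\}.
$$
Being a quadric in $P$ homeomorphic to $\Ss^{N-2}$, it is an ellipsoid. So $Q$ is definite on the directions of $P$, hence positive, and $\Gamma$ is a round sphere for $Q$. Let $O$ be its center and $R$ its radius. We have $R\leq Cr_D$, because the Euclidean diameter of $\Gamma$ is at most $Cr_D$.

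The vectors $Z-O$ and $Z'-O$ are future directed and $Q$-orthogonal to $P$, and $Q$ takes the value $-R^2$ on both. Take a frame with origin $O$ and time axis along $Z+Z'-2O$. After a rotation, with coordinates $(x',x_N,t)$,
$$
\Gamma=\{|x'|=R,\ x_N=t=0\},\qquad \{Z,Z'\}=\{Z_{-a_0},Z_{a_0}\},
$$
where $Z_a=(0,a,\sqrt{R^2+a^2})$ and $4a_0^2=Q(Z-Z')\geq1-\theta^2$. The vector $Z+Z'-2O$ has Euclidean length at most $C$ and satisfies $Q(Z+Z'-2O)=-4(R^2+a_0^2)\leq-c$. Therefore this Lorentz transformation has norm at most $C$.

\step{Step 3: Removing the fold over the cap.} Let $f_D=\max_{|a|\leq a_0}c_{Z_a}$. The graphs of $f$ and $f_D$ are the boundaries of the pasts of $\{Z,Z'\}$ and of the arc $\{Z_a\}$, so they do not depend on the frame.

We compute in the adapted frame. There $\{c_Z=c_{Z'}\}=\{x_N=0\}$, and the image of $D$ is the bounded component of the complement of $\Gamma$ in this hyperplane. Hence the part of the graph of $f$ that lies over $C_D$ in the original frame now lies over the open set
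$$
T=\{|x'|/R+|x_N|/a_0<1\}.
$$
For $x'\neq0$ let $y=(Rx'/|x'|,0)$. Then
$$
c_{Z_a}(x)=|y-(0,a)|-|x-(0,a)|\in\big[-|x-y|,\,|x-y|\big].
$$
If $x\in T$, then $x$ lies on a segment $[y,(0,a)]$ with $|a|<a_0$, and the upper bound is attained. So $f_D=\dist(\cdot,\Gamma)$ on $\overline T$.

If $x\notin T$, the function $a\mapsto c_{Z_a}(x)$ is smooth on $(-a_0,a_0)$. At a critical point, $x$ lies on the half-line from $(0,a)$ through $y$, beyond $y$, and the lower bound is attained. There is no critical point when $x'=0$. The maximum is therefore reached at $a=\pm a_0$, that is, $f_D=f$ outside $T$.

The segments $[y,(0,a)]$ are calibrated for $f_D$. Parametrize $T$ by $x=((1-s)R\omega',sa)$, with $\omega'\in\Ss^{N-2}$, $0<s<1$ and $|a|<a_0$. The volume element is $R^{N-1}(1-s)^{N-2}s\,ds\,da\,d\omega'$, and the distance from $x$ to the nearer end of its segment is $\ell_D=\min(s,1-s)\sqrt{R^2+a^2}$. Since $N\geq3$ and $1<p<2$,
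\begin{equation}\label{onecap}
\int_T\ell_D^{-p}\,dx\leq CR^{N-1}\int_\R(R^2+a^2)^{-p/2}\,da\leq Cr_D^{N-p}.
\end{equation}

Now return to the original frame. Both $f$ and $f_D$ have graphs over all of $\R^N$, and these graphs agree apart from the pieces just described. So $f_D=f$ outside $C_D$, and the modified piece of the graph of $f_D$ lies exactly over $C_D$. By the bound on the Lorentz transformation, \eqref{onecap} holds on $C_D$ as well.

\step{Step 4: Conclusion.} The function $\psi=\max(\psi_0,\sup_Df_D)$ is $1$-Lipschitz. It equals $f_D$ on each $C_D$ and $\psi_0$ elsewhere, so $|\psi-g_0|\leq C$. The segments of Step 3 are calibrated for $\psi$, and a bounded set meets the double cones of only finitely many walls. By \eqref{sum} and \eqref{onecap}, $1/\ell\in L^p_{loc}$. Lemma \ref{lem:ray} concludes the proof. \qed

\section{Solutions generated by holes}\label{sec:holes}

In this section and the next, $g_0$ is smooth with $|\nabla g_0|\leq\theta<1$ and $|\nabla^2g_0|\leq A$. A mollification reduces Theorem \ref{thm:flex} to this case.

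\subsection{The base}

For $v\in\R^N$, let $W_v=(w_v,h_v)$ be the point at Lorentzian distance $\rho$ from $(v,g_0(v))$ in the direction $(\nabla g_0(v),1)$. The function
$$
y\mapsto h_v-\sqrt{\rho^2+|y-w_v|^2}
$$
is tangent to $g_0$ at $v$. It lies below its tangent plane by at least $c_\theta\min(|y-v|^2/\rho,|y-v|)$, and it is at most $g_0(v)+C_\theta\rho-|y-v|$. We use the first bound for $|y-v|\leq c_\theta/A$ and the second one elsewhere. This allows us to fix $\rho$ so small that the function is at most $g_0(y)-c\min(|y-v|^2,|y-v|)$, with $c>0$ independent of $v$.

Given a small $\sigma>0$, choose numbers $\rho_v\in[\rho,\rho+\sigma^2]$ for $v\in\sigma\Z^N$, and set
$$
q_v(X)=Q(X-W_v)+\rho_v^2,\qquad g(y)=\max_{v\in\sigma\Z^N}\Big(h_v-\sqrt{\rho_v^2+|y-w_v|^2}\Big).
$$
The maximum is attained only for $|v-y|\leq C\sigma$. Consequently
\begin{equation}\label{base}
g_0-C\sigma^2\leq g\leq g_0,\qquad|\nabla g-\nabla g_0|\leq C\sigma\ \text{ a.e.}
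\end{equation}
We take $\sigma$ so small that $\Lip(g)\leq(1+\theta)/2$. By Sard's theorem we can choose the $\rho_v$ so that any finitely many $q_v$ have linearly independent gradients on their common zero set.

From now on $Y=(y,g(y))$. Since $g(y)\leq g_0(y)\leq h_v+|y-w_v|$, we have $q_v(Y)\geq0$ for all $v$, with equality exactly when $v$ attains the maximum. Conversely, if $q_v(y,t)\geq0$ for all $v$, then $t\geq g(y)$.

\subsection{The focusing estimate}

A point $W$ strictly below the graph of $g$ defines the \emph{hole}
$$
H_W=\{y:\ Q(Y-W)<0\}.
$$
This is a bounded open set with boundary $\{Q(Y-W)=0\}$. For a set $\mathcal W$ of such points, put $K(\mathcal W)=\R^N\setminus\bigcup_{W\in\mathcal W}H_W$. The \emph{active centers} at $y\in K(\mathcal W)$ are the $W\in\mathcal W$ with $y\in\partial H_W$, together with the $W_v$ with $q_v(Y)=0$.

\begin{pro}\label{pro:focus}
Let $\mathcal W$ be the increasing union of finite sets $\mathcal W_n$, let $K=K(\mathcal W)$ and let $1<p\leq N-\kappa$. Assume that:
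\begin{enumerate}
\item[(H1)] $\delta\Z^N\subset K$;
\item[(H2)] for all $n$ and all $y\in K(\mathcal W_n)$ on the boundary of a hole of $\mathcal W_n$, the active centers at $y$ span an affine space of dimension at most $\kappa$;
\item[(H3)] $\dist(\cdot,K)^{-p}\in L^1_{loc}(\R^N)$.
\end{enumerate}
Then $\psi(x)=\min_{y\in K}\big(g(y)+|x-y|\big)$ belongs to $W^{2,p}_{loc}(\R^N)$, solves \eqref{eik}, and satisfies $g\leq\psi\leq g+\sqrt N\delta$.
\end{pro}

The proof averages quadrics with the same leading part, a familiar device in Lie sphere geometry \cite{Ce}.

\begin{proof}
\step{Step 1: A generic finite arrangement.} Fix $n$. For $W\in\mathcal W_n$ let $q_W=Q(\cdot-W)+\eps_W$ with $0<\eps_W<1/n$, and set
$$
K_n=\{y:\ q_W(Y)\geq0\ \text{ for all }W\in\mathcal W_n\}\supset K .
$$
We write $q_i$ for any of the $q_v$ and $q_W$, and $W_i$ for its center. It is active at $y$ if $q_i(Y)=0$.

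If the $\eps_W$ are small enough, (H2) still holds for the perturbed holes. Otherwise, along a sequence $\eps_W\to0$, a fixed set of centers violating (H2) would be active at points converging to a point of $K(\mathcal W_n)$, and it would be active there too. By Sard's theorem we may also assume that any finitely many $q_i$ have independent gradients on their common zero set.

Define $\psi_n$ like $\psi$, with $K_n$ in place of $K$, and let $\ell_n$ be the associated length. Then $\psi_n$ is $1$-Lipschitz, $\psi_n=g$ on $K_n$, and $g\leq\psi_n\leq g+\sqrt N\delta$ by (H1). Since $\Lip(g)<1$, a calibrated segment contains at most one point of $K_n$, and its length is bounded by a constant $L_0$ independent of $n$.

Let $\widehat K=\{X:\ q_i(X)\geq0\text{ for all }i\}$. This set contains the graph of $g$ over $K_n$. Conversely, let $(y,t)\in\widehat K$. Then $t\geq g(y)$, and for $W=(w,h)\in\mathcal W_n$
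$$
-|y-w|<g(y)-h\leq t-h\leq\sqrt{|y-w|^2+\eps_W},
$$
so that $y\in K_n$. It follows that
\begin{equation}\label{min}
\psi_n(x)=\min\{t+|x-y|:\ (y,t)\in\widehat K\}.
\end{equation}

\step{Step 2: The two ends of a characteristic.} Let $x\notin K_n$, let $Y=(y,t)$ be a minimizer in \eqref{min}, and put $\xi=(x-y)/|x-y|$. Let $I$ be the set of active indices at $y$. It contains a base index. It also contains a hole, since otherwise moving $y$ towards $x$ would decrease $g(y)+|x-y|$. The vectors $Y-W_i$, $i\in I$, are linearly independent, so (H2) gives $|I|\leq\kappa+1$. Thus $S_I=\{q_i=0,\ i\in I\}$ is a manifold of dimension
$$
m=N+1-|I|\geq p .
$$

By the Karush-Kuhn-Tucker conditions, $(-\xi,1)=\sum_{i\in I}\lambda_i\nabla q_i(Y)$ with $\lambda_i\geq0$. Set $\mu_i=\lambda_i/\sum_j\lambda_j$ and $Z=(z,h)=\sum\mu_iW_i$. The multiplier rule says that $Z=Y+L(\xi,1)$, with $L=(2\sum\lambda_j)^{-1}>0$. The difference $\sum\mu_iq_i-Q(\cdot-Z)$ is a constant, and it vanishes at $Y$. Hence
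\begin{equation}\label{cone}
Q(\cdot-Z)=\sum_{i\in I}\mu_iq_i .
\end{equation}
In particular $Q(\cdot-Z)\geq0$ on $\widehat K$, which gives $\psi_n(z)\geq h$. As $\psi_n(z)\leq t+L=h$, the segment $[y,z]$ is calibrated.

All points $Y'\in S_I$ close to $Y$ lie on the graph of $g$ over $K_n$. By \eqref{cone} they also lie on the past cone of $Z$, so the segments $[y',z]$ are calibrated. They have different directions, since each contains only one point of $K_n$. By Lemma \ref{lem:ray}, $z$ is not interior to any calibrated segment. In particular $x\in(y,z]$.

The same facts show that distinct pairs $(Y,Z)$ give disjoint open segments $(y,z)$. Indeed, two such segments that meet are collinear, and then they have the same $y$ and the same $z$.

\step{Step 3: The volume along a characteristic.} The point $Z$ lies in the affine hull of the $W_i$, $i\in I$, which has dimension $|I|-1$. Its barycentric coordinates satisfy $\sum\mu_iq_i(Z)=0$. This polynomial equation is not trivial, because it fails at a base center $W_v$. So $Z$ lies in a countable union of submanifolds of dimension $|I|-2=N-1-m$. In particular the points $z$ form a null set.

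Let $\Sigma$ be one of these submanifolds. The Jacobian of the map
$$
S_I\times\Sigma\times(0,1)\ni(Y,Z,s)\longmapsto(1-s)y+sz\in\R^N
$$
equals $(1-s)^ms^{N-1-m}$ times a function of $(Y,Z)$, by multilinearity of the determinant. By the area formula, Lebesgue measure on $\R^N\setminus K_n$ is therefore a superposition of the measures
$$
w(s)\,ds=(1-s)^ms^{N-1-m}\,ds
$$
on the segments of Step 2.

Fix $\eta>0$ and such a segment, of length $L$. Write $d_n=\dist(\cdot,K_n)$. For $s\leq1/2$ we have $\ell_n\geq sL\geq d_n$. For $s\geq1/2$ we have $\max(\ell_n,\eta)\geq(1-s)\max(L,\eta)$. Since $m\geq p$ and $d_n\leq L$,
$$
\int_{1/2}^1\max(\ell_n,\eta)^{-p}\,w\,ds\leq\max(L,\eta)^{-p}\leq C_N\int_0^{1/2}\max(d_n,\eta)^{-p}\,w\,ds .
$$
We integrate over the segments that meet a ball $B_R$. On $K_n$ we use $\max(\ell_n,\eta)\geq\eta=\max(d_n,\eta)$. This yields
\begin{equation}\label{key}
\int_{B_R}\max(\ell_n,\eta)^{-p}\,dx\leq C_N\int_{B_{R+L_0}}\max(d_n,\eta)^{-p}\,dx .
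\end{equation}

\step{Step 4: Conclusion.} We have $K\subset K_n$, and every cluster point of a sequence $y_n\in K_n$ lies in $K$. Hence $\psi_n\to\psi$ and $d_n\to\dist(\cdot,K)$ locally uniformly. Let $n\to\infty$ in \eqref{key}, using Lemma \ref{lem:ray}(c) and Fatou's lemma, and then let $\eta\to0$. By (H3) we get $1/\ell\in L^p_{loc}$, and Lemma \ref{lem:ray}(b) applies.
\end{proof}

\section{Proof of Theorem \ref{thm:flex}(ii)}\label{sec:random}

We show that Proposition \ref{pro:focus} applies with $\kappa=4N/5$ and $p=N/20000$ when $N$ exceeds an absolute constant. The remaining dimensions are covered by Section \ref{sec:fcd}, after decreasing $c$. Set
$$
b=101,\quad l_0=\lceil\log N\rceil,\quad J=\Big\lfloor\frac N{10\,l_0}\Big\rfloor,\quad M=N^{30},\quad r_k=r_0M^{-k}\ \ (k\geq1).
$$
For large $N$ we have $b^{l_0}\leq N^5$.

Let $\mathcal S$ be the union of $\delta\Z^N$ and of the set of $y$ at which more than $N/10$ base centers are active. By the choice of the $\rho_v$, this closed set is locally covered by finitely many compact pieces of submanifolds of codimension at least $\lfloor N/10\rfloor$, up to a Lipschitz projection. So for every ball $B$,
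\begin{equation}\label{skel}
|B\cap\{\dist(\cdot,\mathcal S)\leq r\}|\leq C_B\,r^{\lfloor N/10\rfloor}\qquad(r\leq1).
\end{equation}

\subsection{The random arrangement}

For each \emph{generation} $k\geq1$ we introduce the following objects. All random variables are independent and uniformly distributed.

\step{Patches.} Cut $\R^N$ into cubes of side $\Theta r_k$, called patches, along a randomly translated grid. The large constant $\Theta=\Theta(N,\theta)$ is fixed in Step 1 of Section \ref{sec:prob}. To the patch with center $y_0$ we attach the frame with origin $(y_0,g(y_0))$ given by the boost of velocity $\nabla g_0(y_0)$. Let $(\xi(y),\gamma(y))$ be the coordinates of $Y$ in this frame. The map $y\mapsto\xi$ is bi-Lipschitz with a constant $C_\theta$, and we identify $y$ with $\xi$.

By \eqref{base}, we can take $\sigma$ and $r_0$ so small that on every closed patch
\begin{equation}\label{flat}
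|\gamma|\leq r_k,\qquad|\gamma(y)-\gamma(y')|\leq\tfrac12|\xi(y)-\xi(y')| .
\end{equation}
The quantity $\mathbf d(y,y')=Q(Y-Y')^{1/2}$ does not depend on the frame. On a patch it satisfies $\mathbf d\leq|\xi-\xi'|\leq2\mathbf d$.

\step{Lattices.} Choose a random $\zeta\in[0,b^{l_0}r_k)^N$. For each \emph{level} $l=1,\dots,l_0$ put $s_l=b^lr_k$, and consider the lattice $\zeta+s_l\Z^N$ in the $\xi$-space of each patch. The index $i$ is a \emph{tie of level $l$} at $y$ if $\xi_i\in\zeta_i+s_l(\Z+\frac12)$. Since $b$ is odd, a tie of level $l$ is also a tie of every smaller level.

\step{Blocks.} There are $l_0J\leq N/10$ \emph{families} $f=(l,j)$, with $1\leq l\leq l_0$ and $1\leq j\leq J$. Each family has a randomly translated grid of cubic \emph{cells} of side $N^3s_l$ in the $\xi$-space, and a random depth
$$
a_f\in\big[0.33\sqrt Ns_l,\ 0.34\sqrt Ns_l\big].
$$
The \emph{box} of a cell is the concentric cube at distance $Ns_l$ from its boundary. Let $\Lambda$ be the set of points of $\zeta+s_l\Z^N$ in the box. If the closed cell lies in the patch, we call $\Lambda\times\{-a_f\}$ a \emph{block}. It is a finite set of points below the graph of $g$. The union of their holes is
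$$
H=\{y:\ \dist(\xi,\Lambda)<a_f+\gamma\},
$$
which we call the hole of the block. Each single hole is star-shaped in the variable $\xi$, because $\gamma$ is a $1$-Lipschitz function of $\xi$. So by \eqref{flat}, $\overline H$ lies within $0.35\sqrt Ns_l$ of the box. In particular it lies in the cell, at distance more than $r_k$ from the boundary of the cell. A cell has diameter at most $N^9r_k$.

At a point $y\in\partial H$, the active centers of the block correspond to the points of $\Lambda$ nearest to $\xi$. Since $\Lambda$ is a product set, they differ only in coordinates that are ties of level $l$. Each such tie contributes at least $s_l^2/4$ to $\dist(\xi,\Lambda)^2\leq(0.35)^2Ns_l^2$. Therefore
\begin{equation}\label{ties}
\text{at a point of $\partial H$ there are at most $N/2$ ties of level $l$.}
\end{equation}

\step{Selection.} Let $\nu_k(y)=0$ if $y$ is not on the boundary of the hole of any block of generation $k$. Otherwise, let $\nu_k(y)$ be the number of such blocks plus the number of ties of level $1$ at $y$. A block of generation $k$, with hole $H$, is \emph{retained} if
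\begin{equation}\label{rule}
\overline H\cap\mathcal S=\emptyset\qquad\text{and}\qquad\sum_{k'<k}\nu_{k'}\leq\frac N{10}\ \text{ on }\overline H .
\end{equation}
Let $\mathcal W$ be the union of the retained blocks, and write it as an increasing union of sets $\mathcal W_n$, each made of finitely many whole blocks. Condition (H1) is clear.

\begin{lem}
Condition (H2) holds with $\kappa=4N/5$.
\end{lem}

\begin{proof}
Let $y$ be as in (H2), and let $k$ be the last generation with an active center at $y$. To span the active centers it suffices to take the active base centers, one center from each active block, and the coordinate directions of the ties.

By \eqref{rule}, the base contributes at most $N/10$, and so do all the generations $k'<k$ together. The active blocks of generation $k$ belong to the same patch and to different families, so there are at most $N/10$ of them. Their ties are all ties of the smallest active level, and there are at most $N/2$ of these by \eqref{ties}. The total is at most $3N/10+N/2$.
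\end{proof}

\subsection{The size of the uncovered set}\label{sec:prob}

It remains to prove that (H3) holds almost surely. We fix $y\in\R^N$.

\step{Step 1: A generation rarely misses $y$.} Say that generation $k$ \emph{covers} $y$ if one of its blocks, retained or not, satisfies $\dist(\xi(y),\Lambda)\leq0.32\sqrt Ns_l$. By \eqref{flat}, the hole of this block then contains the Euclidean ball $B_{r_k/C_\theta}(y)$. We claim that
\begin{equation}\label{miss}
\mathbb P(\text{generation $k$ does not cover }y)\leq N^{-N/150}=M^{-N/4500}.
\end{equation}

Choose $\Theta$ so large that $y$ is within $C_\theta N^9r_k$ of the boundary of its patch with probability at most $N^{-N}$. Outside this event, every cell containing $\xi=\xi(y)$ lies in the patch. We now condition on the grid of patches, which fixes $\xi$.

The numbers $(\xi_i-\zeta_i)/r_k$ are independent and uniform modulo $b^{l_0}$. Write them, modulo $b^{l_0}$, as $\sum_{l=1}^{l_0}\beta_{i,l}b^{l-1}$ plus a remainder in $[-\frac12,\frac12)$, with digits $\beta_{i,l}\in\{-50,\dots,50\}$. The digits are independent and uniform, and
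$$
\frac1{s_l}\dist(\xi,\zeta+s_l\Z^N)\leq\Big(\sum_i(\beta_{i,l}/b)^2\Big)^{1/2}+\frac{\sqrt N}{2b}.
$$
The variables $(\beta_{i,l}/b)^2$ take values in $[0,\frac14]$ and have mean at most $\frac1{12}$. By Hoeffding's inequality, their sum exceeds $(0.315)^2N$ with probability at most
$$
\exp\Big(-32\big((0.315)^2-\tfrac1{12}\big)^2N\Big)\leq e^{-N/125}.
$$
When it does not, $\dist(\xi,\zeta+s_l\Z^N)\leq0.32\sqrt Ns_l$.

For a given family $(l,j)$, the point $\xi$ lies in a box, at distance at least $s_l$ from its boundary, with probability at least $1-3/N$. In that case the lattice point nearest to $\xi$ belongs to $\Lambda$. The probability that this fails for all $j$ is at most $(3/N)^J\leq e^{-N/20}$.

If neither of these two bad events occurs at some level, then $y$ is covered. They are independent for different levels. So the probability in \eqref{miss} is at most $N^{-N}+e^{-Nl_0/130}$, which proves the claim.

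Since the generations are independent, we obtain
\begin{equation}\label{P1}
\mathbb P\big(\text{at least $\tfrac n4$ of the generations $k\leq n$ do not cover }y\big)\leq2^nM^{-Nn/18000}.
\end{equation}

\step{Step 2: Older generations rarely obstruct.} The \emph{marks} of generation $k$ at $y$ are the following numbers, at most $2N$ in all:
$$
\dist\big(\xi_i,\ \zeta_i+s_1(\Z+\tfrac12)\big)\quad(1\leq i\leq N),\qquad\big|\dist(\xi,\Lambda_f)-a_f-\gamma\big|\quad(f\text{ a family}).
$$
Here $\Lambda_f$ belongs to the cell of the family $f$ that contains $\xi$. Say that generation $k$ is \emph{obstructed} at $y$ if more than $N/10$ marks of the generations $k'<k$ at $y$ are at most $4N^9r_k$.

Suppose that a block of generation $k$ covers $y$, and that the second condition in \eqref{rule} fails at a point $y'$. We check that generation $k$ is then obstructed at $y$. If $y'$ is on the boundary of the hole of a block of generation $k'<k$, then $y'$ is at distance more than $r_{k'}$ from the boundary of the older cell. The newer cell is connected and has $\mathbf d$-diameter at most $N^9r_k<r_{k'}/2$, so it is contained in the older one. Every unit counted by $\nu_{k'}(y')$ corresponds to a mark that vanishes at $y'$. This mark is $4$-Lipschitz for $\mathbf d$ on the older cell, and so it is at most $4N^9r_k$ at $y$.

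For a mark $\mu$ of generation $k$, let $t(\mu)$ be the number of $j\geq1$ with $\mu\leq4N^9r_{k+j}$. Let $T_k$ be the sum of $t(\mu)$ over these marks. Given the grid of patches, the first $N$ marks are independent. Given in addition $\zeta$ and the grids of cells, the other marks are independent, since they involve different depths $a_f$. In both cases the conditional probability of $\mu\leq s$ is at most $s/r_k$. Hence the conditional expectation of $M^{t(\mu)/2}$ is at most
$$
1+\sum_{j\geq1}4N^9M^{-j/2}\leq1+8N^{-6},
$$
and $\mathbb E\,M^{T_k/2}\leq(1+8N^{-6})^{2N}\leq2$.

The $T_k$ are independent, and the number of obstructed generations $k\leq n$ is at most $\frac{10}N\sum_{k\leq n}T_k$. Markov's inequality gives
\begin{equation}\label{P2}
\mathbb P\big(\text{at least $\tfrac n4$ of the generations $k\leq n$ are obstructed at }y\big)\leq2^nM^{-Nn/80}.
\end{equation}

\step{Step 3: Conclusion.} Assume that $\dist(y,\mathcal S)>C_\theta N^9r_0M^{-n/2}$ and that neither of the events in \eqref{P1} and \eqref{P2} occurs. Then some generation $k\in(n/2,n]$ covers $y$ and is not obstructed. The covering block satisfies both conditions in \eqref{rule}, so it is retained, and $\dist(y,K)\geq r_n/C_\theta$.

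By Fubini's theorem and \eqref{skel}, for every ball $B$ and for $N$ large,
$$
\mathbb E\,\big|B\cap\{\dist(\cdot,K)<r_n/C_\theta\}\big|\leq C_BM^{-Nn/19000}\qquad\text{for all }n\geq1 .
$$
Summing over $n$, we find $\mathbb E\int_B\dist(x,K)^{-p}\,dx<\infty$ for $p=N/20000$. So (H3) holds almost surely.

Proposition \ref{pro:focus} now provides a $W^{2,p}_{loc}$ solution with $|\psi-g_0|\leq\sqrt N\delta+C\sigma^2$. Since $\delta$ and $\sigma$ can be taken arbitrarily small, Theorem \ref{thm:flex} is proved. \qed

\section{Proofs of Theorem \ref{thm:rigid} and Corollary \ref{cor:AG}}\label{sec:rigid}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Since $\Omega$ is convex, $\psi$ extends to a $1$-Lipschitz function on $\R^N$. Write $u=\nabla\psi$ and $A=\nabla^2\psi$. At a point $x$ of differentiability with $|u(x)|=1$, let $\ell^\pm(x)$ be the supremum of the $t\geq0$ such that
$$
x\pm tu(x)\in\Omega\qquad\text{and}\qquad\psi(x\pm tu(x))=\psi(x)\pm t .
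$$
The corresponding end is \emph{interior} if $\ell^\pm(x)<\infty$ and $x\pm\ell^\pm(x)u(x)\in\Omega$. We argue for $\ell^+$; the case of $\ell^-$ follows by changing the sign of $\psi$.

\step{Step 1: Few characteristics are short.} We claim that for every compact set $B\subset\Omega$,
\begin{equation}\label{short}
|\{x\in B:\ \ell^+(x)<\tau\}|=o(\tau)\quad\text{as }\tau\to0 .
\end{equation}
Let $B'\subset\Omega$ be a compact neighborhood of $B$. Let $\psi_\eta$ and $u_\eta=\nabla\psi_\eta$ be mollifications, and let $X(t,x)$ be the flow of $u_\eta$. For small $\tau$, the trajectories from $B$ stay in $B'$ up to time $\tau$.

Let $G_\eta$ be the set of $x\in B$ for which $\int_0^t|\dv u_\eta|(X(s,x))\,ds$ reaches the value $1$ at some time $t\leq\tau$. Until this happens, the Jacobian of $X(t,\cdot)$ lies between $1/e$ and $e$. Changing variables, we get
$$
|G_\eta|\leq e\,\tau\,\omega(e|G_\eta|),\qquad\text{where }\ \omega(s)=\sup_\eta\ \sup_{E\subset B',\,|E|\leq s}\int_E|\dv u_\eta| .
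$$
As $u\in W^{1,1}_{loc}$, the function $\omega$ is bounded and $\omega(0+)=0$. Thus $|G_\eta|\leq C\tau$, and then $|G_\eta|=o(\tau)$ uniformly in $\eta$.

The function $h_\eta(x)=\tau+\psi_\eta(x)-\max_{\overline B_\tau(x)}\psi_\eta$ is nonnegative and at most $\int_0^\tau(1-|u_\eta|^2)(X(t,x))\,dt$. Therefore
$$
\int_{B\setminus G_\eta}h_\eta\leq e\,\tau\int_{B'}(1-|u_\eta|^2)\longrightarrow0\quad\text{as }\eta\to0 .
$$
So the uniform limit $h$ of the $h_\eta$ vanishes on $B$ outside a set of measure $o(\tau)$. Where it vanishes, $\ell^+\geq\tau$. This proves \eqref{short}.

\step{Step 2: Transport along characteristics.} By \eqref{short}, $\ell^\pm>0$ a.e. By \eqref{up} and \eqref{down}, for a.e. $x$ the eigenvalues of $A(x)$ lie in $[-1/\ell^+,1/\ell^-]$. Moreover $Au=0$ a.e., since $|u|=1$.

For fixed $t$, consider $\Phi_t(x)=x+tu(x)$ on the set where $\ell^\pm>0$ and $-\ell^-<t<\ell^+$. It satisfies $u\circ\Phi_t=u$ and $\Phi_{-t}\circ\Phi_t=\mathrm{id}$. By Lemma \ref{lem:ray}(a), its domain is a countable union of sets on which it is bi-Lipschitz. Hence the change of variables formula holds with Jacobian $\det(I+tA)$, and the chain rule gives
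\begin{equation}\label{ricc}
A\circ\Phi_t=A(I+tA)^{-1}\quad\text{a.e. on the domain of }\Phi_t .
\end{equation}

\step{Step 3: Interior ends are focal points.} We claim that, for a.e. $x$ whose forward end is interior, $-1/\ell^+(x)$ is an eigenvalue of $A(x)$ of multiplicity at least $k$.

Otherwise there are $c>0$, an integer $0\leq m<k$, a compact set $B\subset\Omega$ and a set $E$ of positive measure with the following properties at each $x\in E$. The forward segment lies in $B$, we have $c\leq\ell^+\leq1/c$, the multiplicity of $-1/\ell^+$ is $m$, and all other eigenvalues $\lambda$ satisfy $1+\ell^+\lambda\geq c$. Then on $E$
$$
\det(I+tA)\geq c'(\ell^+-t)^m\quad\text{for }0\leq t<\ell^+ .
$$

If $m=0$, changing variables gives, for every $t>0$,
$$
|B\cap\{\ell^+<\tau\}|\geq c'\,|E\cap\{\ell^+-\tau<t<\ell^+\}| .
$$
Integrating over $t\in(0,1/c)$, we find $|B\cap\{\ell^+<\tau\}|\geq cc'|E|\tau$ for $\tau<c$. This contradicts \eqref{short}.

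If $1\leq m<k$, then $|A\circ\Phi_t|\geq1/(\ell^+-t)$ by \eqref{ricc}. So for every $t>0$
$$
\int_B|A|^k\,dx\geq c'\int_{E\cap\{\ell^+>t\}}(\ell^+-t)^{m-k}\,dx .
$$
The integral of the right side over $t\in(0,1/c)$ is infinite. This contradicts $A\in L^k_{loc}$, and the claim is proved.

Two interior ends would thus produce $2k\geq N$ nonzero eigenvalues, which is impossible because $Au=0$. So for a.e. $x$ at most one end is interior.

\step{Step 4: Proof of (a) and (c).} Let $\Omega^\pm$ be the set of points for which (a) holds with the sign $\pm$. Both sets are relatively closed in $\Omega$, and their union has full measure by Step 3. So the union is $\Omega$, which is (a).

Now let $\Omega=\R^N$. Letting $\tau\to\infty$ in \eqref{down} and \eqref{up}, we see that $\psi$ has a global affine support from below at each point of $\Omega^+$, and from above at each point of $\Omega^-$. If one of these sets is empty, $\psi$ is convex or concave. Otherwise they intersect, by connectedness, and $\psi$ is affine.

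\step{Step 5: Proof of (b).} By scaling we take $R=1$. For $0<\eta\leq1/2$ let $E_\eta=B_1\cap\{\eta\leq\ell^+<2\eta\}$. At a.e. point of $E_\eta$ the forward end is interior, so $\ell^-\geq3$. All eigenvalues of $A$ are then at most $1/3$, and $k$ of them are less than $-1/(2\eta)$. Hence
$$
\det(I-tA)\geq3^{-N}(2\eta)^{-k}\quad\text{for }1\leq t\leq2 .
$$
Consider the sets $\Phi_{-t}(E_\eta)\subset B_3$ for $t=1,1+\eta,1+2\eta,\dots\leq2$. They are disjoint, because $t+\eta\leq\ell^+<t+2\eta$ on them, and there are at least $1/\eta$ of them. Therefore $|E_\eta|\leq C\eta^{k+1}$.

The same bound holds for $\ell^-$. Since $|A|\leq\sqrt N/\min(\ell^+,\ell^-)$, a dyadic summation gives (b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:AG}]
For (i), take $\psi$ from Theorem \ref{thm:flex} with $\delta/2$ in place of $\delta$, and let $\psi_\eps$ be its mollification at scale $\eps$. This function is admissible for small $\eps$. We have $|\nabla^2\psi_\eps|\leq C/\eps$ and $\|\nabla^2\psi_\eps\|_{L^p(\Omega)}\leq C$. We also have $0\leq1-|\nabla\psi_\eps|^2\leq\min(1,2|\nabla\psi-\nabla\psi_\eps|)$ and $\|\nabla\psi-\nabla\psi_\eps\|_{L^p(\Omega)}\leq C\eps$. As $p\leq2$, both terms of $E_\eps(\psi_\eps)$ are $O(\eps^{p-1})$.

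For (ii) and (iii), let $e_0\in[0,\infty]$ be the infimum of $\int_\Omega|\nabla^2\psi|^2$ over the $H^2(\Omega)$ solutions of \eqref{eik} with $|\psi-g_0|\leq\delta$. Testing with these solutions gives $e_\eps\leq\eps e_0$. Conversely, an admissible sequence with $E_\eps(\psi_\eps)\leq C\eps$ is bounded in $H^2(\Omega)$, and its weak limits are such solutions. By lower semicontinuity, $e_\eps/\eps\to e_0$. The infimum $e_0$ is attained if it is finite.

An admissible solution has no calibrated segment joining the center of $\Omega$ to $\partial\Omega$. Indeed, $\psi-g_0$ would vary by at least $(1-\theta)R>2\delta$ along it. In particular the solution is not affine, so $e_0>0$. If $N\leq4$, Theorem \ref{thm:rigid}(a) with $k=2$ shows that there is no admissible solution, so $e_0=\infty$. If $N$ is so large that $p_N>2$, Theorem \ref{thm:flex} gives $e_0<\infty$.
\end{proof}

\end{document}
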